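\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kb}{\overline K}
\newcommand{\tors}{\mathrm{tors}}
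\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\cL}{\mathcal L}

\title[Open image at $p$ and torsion finiteness]{An open image theorem at $p$ and the torsion of abelian varieties over torsion fields in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth projective variety over a function field with algebraically closed constant field of characteristic $p$. We prove that the image of Galois on the $p$-adic \'etale cohomology of $Y$ is open in its Zariski closure. The proof combines crystalline monodromy with $p$-adic transcendence theory. For abelian varieties we obtain an adelic open image theorem which includes the prime $p$. We use it to decide, unconditionally and up to a finite extension of the base field, when an abelian variety over a finitely generated field of characteristic $p$ has infinite torsion over the torsion field of another. For ordinary abelian varieties, the answer can be read off from the $p$-power torsion alone.
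\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$. Ribet \cite{Rib81} proved that $A$ has only finitely many torsion points over the field generated by all roots of unity. Achter, Duan and Wang \cite{ADW} replaced the roots of unity by the torsion points of a second abelian variety. Their question makes sense over any finitely generated field.

\begin{ques}\label{Q:main}
Let $A$ and $B\ne0$ be abelian varieties over a finitely generated field $K$, and let $K_B\subset\Kb$ be the field generated by the torsion points of $B(\Kb)$. When is $A(K_B)_{\tors}$ finite?
\end{ques}

\begin{defn}[following \cite{ADW}]
We call $A$ \emph{potentially torsion infinite} for $B$ if $A(L_B)_{\tors}$ is infinite for some finite extension $L/K$, and \emph{essentially torsion finite} for $B$ otherwise.
\end{defn}

For absolutely simple $A$ over a number field, it is shown in \cite{ADW} that the first alternative holds exactly when $\dim\MT(A\times B)=\dim\MT(B)$, provided that the Mumford--Tate conjecture is true for $A$ and $B$. The conjecture stands in for an open image theorem. A torsion field is governed by the Galois image itself, and one has to know that this image is as large as an algebraic group allows.

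In this paper we prove the required open image theorem in characteristic $p>0$, and we answer Question~\ref{Q:main} there without assuming any conjecture. We do not remove the Mumford--Tate hypothesis over number fields.

In characteristic $p$ the difficulty lies at the prime $p$. For $\ell\ne p$ the geometric $\ell$-adic monodromy group is semisimple, and a compact Zariski dense subgroup of a semisimple group is automatically open. The monodromy group of the $p$-power torsion, however, often has a large center. For instance, two ordinary elliptic curves give characters $\chi$ and $\chi'$ with values in $\Z_p^\times$. A relation $\chi'=\chi^a$ on an open subgroup, with $a\in\Z_p\smallsetminus\Q$, would be invisible to the Zariski closure. Yet it would make the two towers of $p$-power torsion fields essentially equal.

For universal families, the size of the $p$-adic image has been studied since Igusa \cite{Igusa}; see \cite{Rib75,Chai,Hida,vHX}. For an arbitrary family, the Zariski closure is described by D'Addezio's proof \cite{DA23} of Crew's parabolicity conjecture. Our first theorem determines the image itself, up to finite index. It is an analogue in characteristic $p$, and at the prime $p$, of Bogomolov's algebraicity theorem \cite{Bog}.

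\begin{thm}[see Theorem~\ref{T:open} for a more general version]\label{T:A}
Let $k$ be an algebraically closed field of characteristic $p$, let $K/k$ be finitely generated, and let $Y/K$ be smooth and projective. Let $\Gamma$ be the image of $\Gal(K)$ in $\GL(H^*_{\et}(Y_{\Kb},\Q_p))$, and let $M$ be the identity component of its Zariski closure. Then $M$ is reductive, and $\Gamma$ contains an open subgroup of $M(\Q_p)$.
\end{thm}

From now on let $K$ be finitely generated over $\F_p$, and put $\Pi_K=\Gal(K^s/K\Fb)$. For an abelian variety $C/K$ and any prime $\ell$, including $p$, put $T_\ell C=\varprojlim C[\ell^n](\Kb)$ and $V_\ell C=T_\ell C\otimes\Q_\ell$. Let $\Gamma_\ell(C)$ be the image of $\Pi_K$ in $\GL(V_\ell C)$, and let $M_\ell(C)$ be the identity component of its Zariski closure.

\begin{thm}\label{T:B}
The image of $\Pi_K$ in $\Aut(C(\Kb)_{\tors})=\prod_\ell\GL(T_\ell C)$ contains a product $\prod_\ell U_\ell$, taken over all primes, in which each $U_\ell$ is open in $M_\ell(C)(\Q_\ell)$. For almost all $\ell$, one may take $U_\ell$ to be the image of a hyperspecial subgroup of the simply connected cover of $M_\ell(C)$.
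\end{thm}

Points of $p$-power order need not be separable over $K$, so we state finiteness over the perfect closure $K_B^{\perf}$.

\begin{thm}[see Theorem~\ref{T:criterion} for a more detailed version]\label{T:C}
Let $A$ and $B\neq 0$ be abelian varieties over $K$, with $A$ absolutely simple, and let $\ell\ne p$. Then $A$ is potentially torsion infinite for $B$ if and only if
\begin{equation}\label{E:dim}
\dim M_\ell(A\times B)=\dim M_\ell(B).
\end{equation}
This condition is independent of $\ell$, and can be tested on the Frobenius eigenvalues at one suitable closed point. When it fails, $A(L_B^{\perf})_{\tors}$ is finite for every finite extension $L/K$.
\end{thm}

The groups in \eqref{E:dim} are geometric monodromy groups because $K_B$ contains $\Fb$. In particular, a nonzero constant abelian variety has infinite torsion over every $K_B$. No lift to characteristic zero is involved. This matters, since the analogues of the Mumford--Tate conjecture formulated with lifts can fail in characteristic $p$; see \cite[\S1.1]{BJ}.

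Let $I_A/K\Fb$ be the Galois extension with group $\Gamma_p(A)$. We call it the \emph{Igusa tower} of $A$.

\begin{thm}[also Theorem~\ref{T:ordinary} and Corollary~\ref{C:elliptic}]\label{T:D}
Suppose in addition that $A$ and $B$ are ordinary. Then $A$ is potentially torsion infinite for $B$ if and only if $I_AI_B/I_B$ is finite.

Two non-isotrivial elliptic curves are geometrically isogenous if and only if the intersection of their Igusa towers is infinite over $K\Fb$.
\end{thm}

Here is the idea behind Theorem~\ref{T:A}. Openness reduces to the assertion that every $p$-adic linear relation among the logarithms of certain characters of the geometric fundamental group comes from rational relations. Frobenius elements do not lie in that group, but their products of degree zero do, and on these the characters take algebraic values. By a theorem of Waldschmidt, an irrational relation would confine the values of some geometrically infinite character to a group of finite rank. Weights and slopes then leave only finitely many normalized values, which contradicts Chebotarev's theorem.

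The paper is organized as follows. Section~\ref{S:prelim} recalls what we need on monodromy groups and $p$-adic logarithms. Section~\ref{S:open} contains the open image theorems. Section~\ref{S:pairs} treats torsion finiteness, and Section~\ref{S:app} applies the results to Igusa towers.

We end the introduction by describing our debts to earlier work.
\begin{enumerate}
\item The reductivity in Theorem~\ref{T:A} is a consequence of \cite{DA23}; what is new is the openness. Reducing such a question to the center of the monodromy group is classical. For Igusa varieties over Shimura varieties, the abelian part is handled in \cite{vHX} by means specific to that setting.
\item The use of transcendence to prove that an abelian representation is algebraic comes from Serre \cite[Ch.~III]{Serre68} and Henniart \cite{Henniart}, who worked over number fields.
\item Away from $p$, Theorem~\ref{T:B} is due to Cadoret--Hui--Tamagawa \cite{CHT} and B\"ockle--Gajda--Petersen \cite{BGP}. The study of the kernel of $M_\ell(A\times B)\to M_\ell(B)$ in Section~\ref{S:pairs} follows the strategy of \cite{ADW}.
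\item Earlier finiteness theorems for torsion in characteristic $p$ concern abelian extensions \cite{BLV,Zarhin}, perfect closures \cite{AD}, and separable $p$-power torsion \cite{DA23}.
\end{enumerate}

\section{Preliminaries}\label{S:prelim}

We identify $\Gal(K)=\Gal(K^s/K)$ with $\Aut(\Kb/K)$. A \emph{model} of $K$ is a smooth connected $\F_p$-variety $X$ with function field $K$. For a closed point $x$, put $\deg x=[\kappa(x):\F_p]$, and let $\Frob_x\in\pi_1(X)$ be an arithmetic Frobenius element. We fix an embedding $\Qb\subset\C_p$.

\subsection{Monodromy away from $p$}

Let $C/K$ be an abelian variety, and let $X$ be a model over which $C$ extends to an abelian scheme. For $\ell\ne p$, let $G_\ell(C)$ be the identity component of the Zariski closure of the image of $\Gal(K)$ in $\GL(V_\ell C)$. Neither $G_\ell(C)$ nor $M_\ell(C)$ changes under a finite extension of $K$. We use the following facts.

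\begin{enumerate}[label=(F\arabic*)]
\item\label{F:Tate} The $\Gal(K)$-module $V_\ell C$ is semisimple, with commutant $\End_K(C)\otimes\Q_\ell$. For almost all $\ell$, the module $C[\ell]$ is semisimple, with commutant $\End_K(C)/\ell$. This is due to Tate, Zarhin and Mori; see \cite{Zarhin}.
\item\label{F:ss} The group $M_\ell(C)$ is semisimple \cite[1.3.9, 3.4.13]{Deligne}. Since $\Gal(K)/\Pi_K$ is abelian, it is the derived group of $G_\ell(C)$.
\item\label{F:tori} Call $x$ \emph{regular} for $C$ if the group generated by the Frobenius eigenvalues of $C_x$ has the largest rank attained at any closed point of $X$. This rank equals the rank of $G_\ell(C)$ for every $\ell\ne p$. This is Serre's theorem on Frobenius tori \cite{Serre81}; see also \cite[\S4.2]{DA20}.
\item\label{F:hyper} For almost all $\ell$, the group $\Gamma_\ell(C)$ contains the image of a hyperspecial subgroup of the simply connected cover of $M_\ell(C)$ \cite[Theorem~1.2]{CHT}.
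\item\label{F:ind} There is an open subgroup of $\Pi_K$ whose image in $\prod_{\ell\ne p}\GL(T_\ell C)$ is the product of its images in the factors \cite{BGP}.
\end{enumerate}

\subsection{Crystalline monodromy}\label{SS:crys}

Let $Y/K$ be smooth and projective, and let $H$ be the sum of some of the groups $H^i_{\et}(Y_{\Kb},\Q_p)$. Let $M$ be the identity component of the Zariski closure of the image of $\Pi_K$ in $\GL(H)$.

Over a small enough model $X$, the variety $Y$ extends to a smooth projective family. Its relative crystalline cohomology in the chosen degrees is an $F$-isocrystal $\mathcal E$ with constant Newton polygon, which comes from an overconvergent $F$-isocrystal $\mathcal E^\dagger$ \cite{Lazda} (for abelian schemes, \cite{Etesse}). The action on $H$ factors through $\pi_1(X)$, and $H$ is the representation attached to the unit-root part of $\mathcal E$; see \cite{Crew87} and \cite[II.5]{Illusie}. In particular, the eigenvalues of $\Frob_x^{-1}$ on $H$ are among the crystalline Frobenius eigenvalues of $Y_x$.

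After extending the constant field, choose a rational point $x_0$ of $X$. Let $\bV$ be the fiber of $\mathcal E$ at $x_0$, with scalars extended to $\C_p$, and let $\bS\subset\bV$ be its part of slope zero. Let $\bP\subset\bM\subset\GL(\bV)$ be the identity components of the monodromy groups of the isocrystals underlying $\mathcal E$ and $\mathcal E^\dagger$. The next two propositions assemble known results.

\begin{prop}\label{P:crys}
The group $\bM$ is semisimple, and $\bP$ is the parabolic subgroup of $\bM$ which stabilizes the slope filtration. There is an isomorphism $H\otimes\C_p\cong\bS$ which identifies $M_{\C_p}$ with the image of $\bP$. The group $M$ is reductive.
\end{prop}

\begin{proof}
By \cite{KM}, $\mathcal E^\dagger$ is a sum of pure objects. Its underlying overconvergent isocrystal is therefore semisimple, and so is the group $\bM$ \cite[\S\S3.4--3.5]{DA20}. The description of $\bP$ is \cite[Theorem~1.1.1]{DA23}. The monodromy group of a unit-root isocrystal is, after extension of scalars, the Zariski closure of the geometric image of the attached representation \cite[Proposition~3.7]{Crew92}. This gives the second assertion.

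The Frobenius at $x_0$ normalizes $\bM$. Hence so does the diagonalizable group $D$ generated by its semisimple part. A multiple of the $p$-adic valuation of the eigenvalues defines a cocharacter $\nu$ of $D$ which splits the slope filtration. Thus $\bP$ acts on the graded pieces, and in particular on $\bS$, through the centralizer of $\nu$ in $\bM$. This centralizer is reductive.
\end{proof}

Now take $Y=A\times B$ and $H=H^1=(V_pA\oplus V_pB)^\vee$. Then $M=M_p(A\times B)$, and there are decompositions $\bV=\bV_A\oplus\bV_B$ and $\bS=\bS_A\oplus\bS_B$.

\begin{prop}\label{P:companion}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\ell\ne p$, and embed $\Q_\ell$ in $\C_p$ as an abstract field. There is an isomorphism $\bM\cong M_\ell(A\times B)_{\C_p}$ under which $\bV_A$ and $\bV_B$ correspond to the duals of $V_\ell A$ and $V_\ell B$.
\item If $B$ is ordinary, an element of $\bP$ which acts trivially on $\bS_B$ acts unipotently on $\bV_B$.
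\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem~1.2.1]{DA20}, the connected arithmetic monodromy group of a semisimple compatible system, together with its tautological representation, is independent of the place after extension of scalars. This includes the places above $p$. Apply this to the semisimplified $H^1$ of $A\times B^m$, with $m>2\dim A$, and pass to derived groups. An irreducible representation which occurs $a$ times for $A$ and $b$ times for $B$ occurs $a+mb$ times for $A\times B^m$. Since $a<m$, this number determines $a$ and $b$. This proves (a).

For (b), a polarization gives a $\bP$-invariant perfect pairing between $\bS_B$ and $\bV_B/\bS_B$.
\end{proof}

\subsection{Logarithms of algebraic numbers}

Let $\log_p$ be the $p$-adic logarithm on the units of $\mathcal O_{\C_p}$. Its kernel is the group of roots of unity. Let $\cL\subset\C_p$ be the $\Q$-vector space of logarithms of those units which lie in $\Qb$.

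\begin{thm}[Waldschmidt--Masser; see \cite{Wald} and, for this form, \cite{Dasgupta}]\label{T:WM}
Let $\Lambda$ be a $d\times n$ matrix with entries in $\cL$ and rank less than $dn/(d+n)$. Then there are $P\in\GL_d(\Q)$ and $Q\in\GL_n(\Q)$ such that $P\Lambda Q$ has a zero block of size $d'\times n'$, where $d'/d+n'/n>1$.
\end{thm}

The following consequence goes back to Emsalem \cite{Emsalem}. We include the deduction.

\begin{lemma}\label{L:logs}
Let $W\subset\C_p^d$ be a $\C_p$-subspace with $W\cap\Q^d=0$. Then $\dim_\Q(W\cap\cL^d)\le d!$.
\end{lemma}

\begin{proof}
We use induction on $d$. If $d\le1$, then $W=0$. Otherwise, suppose that $W\cap\cL^d$ contains $n>d!$ vectors which are independent over $\Q$, and take them as the columns of $\Lambda$. Since $n>d(d-1)$, the rank of $\Lambda$ is at most $d-1<dn/(d+n)$.

By Theorem~\ref{T:WM}, there are $n'$ independent rational combinations of the columns which lie in $U\otimes\C_p$, where $U\subset\Q^d$ has codimension $d'$ and $d'/d+n'/n>1$. The inequality forces $d',n'\ge1$. The combinations are nonzero, so $d'<d$, and therefore $n'>n/d>(d-1)!$. This contradicts the induction hypothesis for $W\cap(U\otimes\C_p)$.
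\end{proof}

\section{The open image theorem}\label{S:open}

\subsection{Characters of Weil type}

Let $X$ be a smooth connected $\F_p$-variety. The geometric fundamental group $\pi_1^{g}(X)$ is the kernel of the map $\deg\colon\pi_1(X)\to\Gal(\F_p)=\widehat\Z$, which sends $\Frob_x$ to $\deg x$. Absolute values on $\Qb$ are normalized so as to extend the usual ones on $\Q$.

\begin{defn}
A continuous representation of $\pi_1(X)$ over a finite extension of $\Q_p$ is \emph{of Weil type} if there is a finite set $\Sigma\subset\mathbb R$ with the following property. For every closed point $x$, each eigenvalue $\alpha$ of $\Frob_x$ lies in $\Qb$, satisfies $|\alpha|_v=1$ for all $v\nmid p\infty$, and satisfies
\[
\frac{\log|\alpha|_v}{\deg x}\in\Sigma\qquad\text{for all }v\mid p\infty.
\]
\end{defn}

This property is preserved by extension of scalars, subrepresentations, duals and tensor products, and by pullback along morphisms $X'\to X$.

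\begin{exa}\label{E:Weil}
The representation $H$ of \S\ref{SS:crys} is of Weil type. Indeed, by \cite{KM} the crystalline Frobenius polynomial of $Y_x$ in degree $i$ has integer coefficients, and its roots are Weil numbers of weight $i$. Their normalized valuations at any place above $p$ are slopes. These lie in $[0,i]$, and their denominators are at most the $i$-th Betti number.
\end{exa}

\begin{prop}\label{P:rational}
Let $\chi_1,\dots,\chi_d$ be characters of $\pi_1(X)$ of Weil type, and put
\[
\psi=(\log_p\chi_1,\dots,\log_p\chi_d)\colon\pi_1(X)\longrightarrow\C_p^d.
\]
Then the $\C_p$-span $W$ of $\psi(\pi_1^g(X))$ is spanned by vectors in $\Q^d$.
\end{prop}

\begin{proof}
We may assume that $\dim X>0$. Put $W_0=W\cap\Q^d$. Let $t\in\Z^d$ be orthogonal to $W_0$, and put $\chi=\prod_i\chi_i^{t_i}$. It suffices to prove that $\log_p\chi=t\cdot\psi$ vanishes on $\pi_1^g(X)$.

\emph{Step 1: the values of $\chi$ at Frobenius elements have finite rank.} Fix a closed point $y$. For every closed point $x$, the element
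\[
g_x=\Frob_x^{\deg y}\Frob_y^{-\deg x}
\]
has degree zero, so $\psi(g_x)\in W\cap\cL^d$. The image of $W$ in $(\Q^d/W_0)\otimes\C_p$ contains no nonzero rational vector. By Lemma~\ref{L:logs}, the images of the $\psi(g_x)$ in this quotient span a finite-dimensional $\Q$-vector space. Hence so do the numbers
\[
t\cdot\psi(g_x)=\deg y\cdot\log_p\chi(\Frob_x)-\deg x\cdot\log_p\chi(\Frob_y),
\]
and therefore so do the numbers $\log_p\chi(\Frob_x)$. As the kernel of $\log_p$ is torsion, the elements
\[
b_x=\chi(\Frob_x)\otimes\frac1{\deg x}\in\Qb^\times\otimes\Q
\]
span a finite-dimensional space. They therefore lie in $F^\times\otimes\Q$ for a single number field $F$.

\emph{Step 2: there are only finitely many $b_x$.} By Kronecker's theorem, an element of $F^\times\otimes\Q$ is determined by its absolute values at the places of $F$. The character $\chi$ is of Weil type. So $b_x$ has absolute value $1$ away from $p\infty$, and has finitely many possible absolute values at each of the finitely many remaining places. Consequently $\log_p\chi(\Frob_x)/\deg x$ takes only finitely many values $c_1,\dots,c_r\in\C_p$.

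\emph{Step 3: conclusion.} Let $\deg_p\colon\pi_1(X)\to\Z_p$ be the $p$-component of $\deg$. The continuous class function
\[
g\longmapsto\prod_{j=1}^r\bigl(\log_p\chi(g)-c_j\deg_p g\bigr)
\]
vanishes at all Frobenius elements. By Chebotarev's theorem it vanishes identically. On $\pi_1^g(X)$ it is equal to $(\log_p\chi)^r$.
\end{proof}

\subsection{Openness at $p$}

To allow arbitrary constant fields, we work in a relative setting. Let $f\colon X\to S$ be a smooth surjective morphism of smooth connected $\F_p$-varieties, with geometrically connected fibers. Let $\Pi\subset\pi_1(X)$ be the image of the fundamental group of the geometric generic fiber. It is a closed normal subgroup, contained in $\pi_1^g(X)$.

\begin{lemma}\label{L:relative}
In the notation of Proposition~\ref{P:rational}, the $\C_p$-span of $\psi(\Pi)$ is also spanned by vectors in $\Q^d$.
\end{lemma}

\begin{proof}
For a closed point $s\in S$, let $\Pi_s$ be the image of $\pi_1^g(X_s)$ in $\pi_1(X)$, defined up to conjugacy. We claim that $\Pi$ is the smallest closed normal subgroup containing all the $\Pi_s$. In other words, a connected Galois \'etale cover $X'\to X$ splits over the geometric generic fiber if and only if it splits over the geometric fiber at every closed point.

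If $X'$ splits over the geometric generic fiber, then its function field is obtained from a finite extension of $\F_p(S)$. Let $S'$ be the normalization of $S$ in that extension. Since $f$ is smooth, $X\times_SS'$ is normal, and so it equals $X'$. Thus $X'$ splits over every geometric fiber. The converse holds because the number of geometric components of the fibers of $X'\to S$ is constant on a dense open subset of $S$.

By the claim, the span of $\psi(\Pi)$ is the sum of the spans of the $\psi(\Pi_s)$. Each of these is rational, by Proposition~\ref{P:rational} applied to $X_s$.
\end{proof}

\begin{thm}\label{T:open}
Let $\rho\colon\pi_1(X)\to\GL(V)$ be a $\Q_p$-representation of Weil type. Suppose that the identity component $M$ of the Zariski closure of $\rho(\Pi)$ is reductive. Then $\rho(\Pi)$ contains an open subgroup of $M(\Q_p)$.
\end{thm}

\begin{proof}
We may replace $X$ by a connected finite \'etale cover, replace $S$ by its normalization in that cover, and shrink $S$. This replaces $\rho(\Pi)$ by an open subgroup. We may therefore assume that the Zariski closure $G$ of $\rho(\pi_1(X))$ is connected, and that $\rho(\Pi)\subset M(\Q_p)$.

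Let $\mathfrak g$ be the Lie algebra of the $p$-adic Lie group $\rho(\Pi)$. Write $\mathfrak m=\Lie M=[\mathfrak m,\mathfrak m]\oplus\mathfrak z$, where $\mathfrak z$ is the center. Since $\mathfrak m$ is the algebraic hull of $\mathfrak g$, we have $[\mathfrak m,\mathfrak m]=[\mathfrak g,\mathfrak g]$ by \cite[Corollary~7.9]{Borel}. Hence $\mathfrak g=[\mathfrak m,\mathfrak m]\oplus\mathfrak a$ for a subspace $\mathfrak a\subset\mathfrak z$. We must show that $\mathfrak a=\mathfrak z$.

Over a suitable finite extension $E/\Q_p$, let $V_1,\dots,V_d$ be the absolutely isotypic components of $V$ under $M$. The connected group $G$ normalizes $M$, so it preserves each $V_i$. The characters $\chi_i=\det V_i$ of $G$ therefore define characters of $\pi_1(X)$ of Weil type. Let $\delta\colon\mathfrak m\otimes\C_p\to\C_p^d$ be the differential of $(\chi_1,\dots,\chi_d)$. It kills $[\mathfrak m,\mathfrak m]$. It is injective on $\mathfrak z\otimes\C_p$, since this space acts by scalars on each $V_i$. The span of $\psi(\Pi)$ is $W=\delta(\mathfrak a\otimes\C_p)$.

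Let $t\in\Z^d$ be orthogonal to $W$. On $\Pi$, the character $\prod\chi_i^{t_i}$ takes values in the finite group of roots of unity of $E$. Since $\rho(\Pi)$ is Zariski dense in the connected group $M$, this character is trivial on $M$. So $t$ is orthogonal to $\delta(\mathfrak z\otimes\C_p)$. By Lemma~\ref{L:relative}, such vectors $t$ cut out $W$. Thus $\delta(\mathfrak z\otimes\C_p)\subset\delta(\mathfrak a\otimes\C_p)$, and $\mathfrak a=\mathfrak z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Choose a finitely generated subfield $k_0\subset k$ and a finitely generated regular extension $K_0/k_0$ such that $K$ is the fraction field of $K_0\otimes_{k_0}k$ and $Y$ descends to $Y_0/K_0$. Spread out $K_0/k_0$ to a morphism $f\colon X\to S$ as above, with $X$ small enough for \S\ref{SS:crys} to apply to $Y_0$. By proper base change, $Y$ and $Y_0$ have the same geometric $p$-adic \'etale cohomology. The image of $\Gal(K)$ in $\pi_1(X)$ is $\Pi$.

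The representation is of Weil type by Example~\ref{E:Weil}. The connected Zariski closure of the image of $\pi_1^g(X)$ is reductive by Proposition~\ref{P:crys}. Hence so is its normal subgroup $M$, and Theorem~\ref{T:open} applies.
\end{proof}

\subsection{The adelic image}

\begin{proof}[Proof of Theorem~\ref{T:B}]
We are free to replace $K$ by a finite extension. Write $\Gamma_\ell=\Gamma_\ell(C)$. By \ref{F:ind}, we may assume that $\Pi_K$ surjects onto $\Gamma'=\prod_{\ell\ne p}\Gamma_\ell$. Each $\Gamma_\ell$ contains an open subgroup of $M_\ell(C)(\Q_\ell)$. For $\ell\ne p$ this follows from \ref{F:ss} and \cite[Corollary~7.9]{Borel}. For $\ell=p$ it follows from Theorem~\ref{T:open}, Example~\ref{E:Weil} and Proposition~\ref{P:crys}, with $S$ the spectrum of the constant field of $K$.

By Goursat's lemma, the image of $\Pi_K$ in $\Gamma_p\times\Gamma'$ is the fiber product over a common quotient $Q$. The group $Q$ is a compact $p$-adic Lie group. It has a torsion-free open pro-$p$ subgroup, so its finite subgroups have bounded order. For $\ell\ne p$, the group $\Gamma_\ell$ is virtually pro-$\ell$, and so its image in $Q$ is a finite normal subgroup. Any finitely many of these images generate a finite subgroup, and all of them together generate a dense one. Hence $Q$ is finite.

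The image of $\Pi_K$ is thus open in $\prod_\ell\Gamma_\ell$. It contains a product of open subgroups of the $\Gamma_\ell$, almost all equal to $\Gamma_\ell$. Now apply \ref{F:hyper}.
\end{proof}

\section{Torsion-finite pairs in characteristic $p$}\label{S:pairs}

Let $A$ and $B\ne0$ be abelian varieties over $K$. Let $H_B\subset\Gal(K)$ be the kernel of the action on $B(\Kb)_{\tors}$. Its fixed field in $\Kb$ is $K_B^{\perf}$. By the Weil pairing, $K_B$ contains all roots of unity, so $H_B\subset\Pi_K$. For every prime $\ell$, put
\[
N_\ell=\ker\bigl(M_\ell(A\times B)\to M_\ell(B)\bigr)^\circ.
\]
This group is reductive, is semisimple if $\ell\ne p$, and acts faithfully on $V_\ell A$. Let the $U_\ell$ be given by Theorem~\ref{T:B} for $A\times B$. Then
\begin{equation}\label{E:contains}
\text{the image of $H_B$ in $\GL(V_\ell A)$ contains $U_\ell\cap N_\ell(\Q_\ell)$.}
\end{equation}
Indeed, an element of this intersection, placed at $\ell$ and extended by the identity at all other primes, fixes every torsion point of $B$.

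\subsection{The structure of the torsion subgroup}

\begin{prop}\label{P:structure}
The group $A(K_B^{\perf})_{\tors}$ is the direct sum of a finite group and a divisible group. If $(V_\ell A)^{N_\ell}=0$ for every prime $\ell$, then it is finite.
\end{prop}

\begin{proof}
The $\ell$-primary part is $(V_\ell A/T_\ell A)^{H_B}$. This is the sum of a finite group and a divisible group of corank $\dim(V_\ell A)^{H_B}$. An open subgroup of $N_\ell(\Q_\ell)$ is Zariski dense in $N_\ell$, so \eqref{E:contains} gives $(V_\ell A)^{H_B}\subset(V_\ell A)^{N_\ell}$. It remains to prove that the $\ell$-primary part is divisible for large $\ell$.

Since $H_B$ is normal in $\Gal(K)$, the subspace $A[\ell]^{H_B}$ is a Galois submodule. By \ref{F:Tate} it is the image of an idempotent of $\End_K(A)/\ell$. Lift this to an idempotent $e\in\End_K(A)\otimes\Z_\ell$. Then $H_B$ acts on $eT_\ell A$ through $1+\ell\End(eT_\ell A)$, which is a torsion-free pro-$\ell$ group for $\ell\geq 3$.

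Let $J$ be a $\Q_\ell$-simple factor of the simply connected cover of $N_\ell$. It is a direct factor of the simply connected cover of $M_\ell(A\times B)$. By \eqref{E:contains}, there is a reductive $\Z_\ell$-model $\mathcal J$ of $J$ such that $\mathcal J(\Z_\ell)$ acts on $V_\ell A$ through the image of $H_B$. Let $\mathcal T$ be a maximal torus of $\mathcal J$. The group $\mathcal T(\F_\ell)$ has order prime to $\ell$ and at least $\ell-1$, and it lifts to a finite subgroup of $\mathcal T(\Z_\ell)$. This subgroup must act trivially on $eV_\ell A$. For large $\ell$ it is not central in $J$, because the order of the center is bounded in terms of $\dim(A\times B)$. Hence $J$ acts trivially on $eV_\ell A$. As $J$ was arbitrary, so does $N_\ell$.

Since $H_B\subset\Pi_K$, an open subgroup of $H_B$ acts on $V_\ell(A\times B)$ through $N_\ell$. The image of $H_B$ on $eT_\ell A$ is therefore finite. Being torsion-free, it is trivial. Finally, $H_B$ fixes no nonzero element of $(1-e)A[\ell]$. So $(V_\ell A/T_\ell A)^{H_B}=eV_\ell A/eT_\ell A$, which is divisible.
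\end{proof}

\subsection{Comparison of the primes}

\begin{lemma}\label{L:p to l}
If $(V_pA)^{N_p}\ne0$, then $(V_\ell A)^{N_\ell}\ne0$ for every $\ell\ne p$.
\end{lemma}

\begin{proof}
For a reductive group, a representation has a nonzero fixed vector if and only if its dual does. So $N_p$ fixes a vector $v\ne0$ in $\bS_A$. Let $\bN$ be the identity component of the kernel of $\bM$ on $\bV_B$. Since $\bN$ is normal and $\bP$ is parabolic, $\bP$ contains a Borel subgroup of $\bN$. This Borel subgroup is connected and acts trivially on $\bS_B$. Its image in $M_p(A\times B)_{\C_p}$ thus lies in $N_p$, and so it fixes $v$.

The orbit map $\bN\to\bV_A$ of $v$ now factors through the flag variety of $\bN$, and is therefore constant. Thus $\bN$ fixes $v$, and we conclude by Proposition~\ref{P:companion}(a).
\end{proof}

To compare the primes $\ell\ne p$ with each other, we use Frobenius eigenvalues. Enlarge $K$ so that all endomorphisms of $A$ and $B$ are defined over $K$. Choose a model $X$ over which both extend to abelian schemes. Let $E_A$ be the center of $\End^0(A)$. For a closed point $x$, let $\pi_x$ be the Frobenius endomorphism of $A_x$. Then $E_A[\pi_x]\subset\End^0(A_x)$ is a finite \'etale $\Q$-algebra.

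For a homomorphism $\tau\colon E_A\to\Qb$, let $\Psi_{x,\tau}(A)\subset\Qb^\times\otimes\Q$ be the span of the ratios $\varphi(\pi_x)/\varphi'(\pi_x)$, where $\varphi,\varphi'\colon E_A[\pi_x]\to\Qb$ extend $\tau$. Put
\[
\Psi_x(A)=\sum_\tau\Psi_{x,\tau}(A),
\]
and define $\Psi_x(B)$ in the same way. These spaces involve no choice of $\ell$. For $\sigma\in\Gal(\Q)$ we have $\sigma\Psi_{x,\tau}(A)=\Psi_{x,\sigma\tau}(A)$. In particular, $\Psi_x(A)$ and $\Psi_x(B)$ are stable under $\Gal(\Q)$.

\begin{lemma}\label{L:Frob}
Suppose that $A$ is absolutely simple, and let $\ell\ne p$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $N_\ell=1$;
\item $(V_\ell A)^{N_\ell}\ne0$;
\item $\Psi_x(A)\subset\Psi_x(B)$ for every closed point $x$;
\item $\Psi_x(A)\subset\Psi_x(B)$ for some $x$ which is regular for $A\times B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an embedding $\Qb\subset\Qb_\ell$, and work over $\Qb_\ell$. Let $T$ be a maximal torus of $G=G_\ell(A\times B)$. By \ref{F:Tate}, the eigenspaces $V_\tau$ of $E_A$ on $V_\ell A$ are the isotypic components for $G$. Let $R_\tau\subset X^*(T)\otimes\Q$ be spanned by the differences of the weights of $V_\tau$. It is the span of the roots of those simple factors of $G$ which act nontrivially on $V_\tau$.

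Let $R_B$ be the sum of the analogous spaces for $B$. By \ref{F:ss}, it is the span of the roots of the simple factors not contained in $N_\ell$. The root spans of distinct simple factors are linearly independent. Since $N_\ell$ is normal in $G$ and $V_\tau$ is isotypic, we get
\begin{equation}\label{E:roots}
V_\tau^{N_\ell}\ne0\iff N_\ell\text{ acts trivially on }V_\tau\iff R_\tau\subset R_B.
\end{equation}

Given $x$, choose $T$ so that it contains a positive power $\Frob_x^n$ of the semisimple element $\Frob_x$. Consider the linear map
\[
\varepsilon_x\colon X^*(T)\otimes\Q\to\Qb^\times\otimes\Q,\qquad\chi\mapsto\chi(\Frob_x^n)\otimes\tfrac1n.
\]
It sends $R_\tau$ onto $\Psi_{x,\tau}(A)$ and $R_B$ onto $\Psi_x(B)$. If $x$ is regular, then $\varepsilon_x$ is injective by \ref{F:tori}.

Clearly (a) implies (b), and (c) implies (d). If (b) holds, then \eqref{E:roots} provides one $\tau$ such that $\Psi_{x,\tau}(A)\subset\Psi_x(B)$ for all $x$. Since $E_A$ is a field, $\Gal(\Q)$ permutes its embeddings transitively, and (c) follows. If (d) holds, then $R_\tau\subset R_B$ for all $\tau$. By \eqref{E:roots}, $N_\ell$ acts trivially on $V_\ell A$, which gives (a).
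\end{proof}

\subsection{Potentially torsion infinite pairs}

\begin{thm}\label{T:criterion}
Let $A$ and $B\ne0$ be abelian varieties over a finitely generated field $K$ of characteristic $p$, with $A$ absolutely simple. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $A$ is potentially torsion infinite for $B$;
\item $A(L_B^{\perf})_{\tors}$ is infinite for some finite extension $L/K$;
\item $\dim M_\ell(A\times B)=\dim M_\ell(B)$ for some, or equivalently every, $\ell\ne p$;
\item after enlarging $K$ as above, $\Psi_x(A)\subset\Psi_x(B)$ for some point $x$ regular for $A\times B$, or equivalently for every closed point $x$;
\item for every $\ell\ne p$, all $\ell$-power torsion points of $A$ are defined over $K_B(A[\ell^2])$.
\end{enumerate}
\end{thm}

\begin{proof}
The equality in (c) says that $N_\ell=1$. So Lemma~\ref{L:Frob} shows that all the versions of (c) and (d) are equivalent.

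Assume (c). Then $H_B$ acts on $T_\ell A$ through a finite group. The group $1+\ell^2\End(T_\ell A)$ is torsion-free, so an element of $H_B$ which fixes $A[\ell^2]$ acts trivially. The points of $\ell$-power order are separable over $K$, and (e) follows. Clearly (e) implies (a), and (a) implies (b).

Suppose that (c) fails. Then $(V_\ell A)^{N_\ell}=0$ for all $\ell\ne p$ by Lemma~\ref{L:Frob}, and also for $\ell=p$ by Lemma~\ref{L:p to l}. The groups $N_\ell$ do not change under a finite extension $L/K$. Proposition~\ref{P:structure}, applied over $L$, shows that (b) fails.
\end{proof}

This proves Theorem~\ref{T:C}. It also decides essential torsion finiteness for arbitrary $A$, since that property holds for $A$ exactly when it holds for each absolutely simple isogeny factor. To certify essential torsion finiteness, it is enough to find one closed point, regular or not, at which the inclusion in (d) fails.

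\section{Applications}\label{S:app}

\subsection{Ordinary abelian varieties}

\begin{cor}\label{C:Levi}
Let $B/K$ be ordinary, and let $\ell\ne p$. Over $\C_p$, the Lie algebra of $\Gal(I_B/K\Fb)$ is isomorphic to that of a Levi subgroup of $M_\ell(B)$. In particular, it has the same rank as $M_\ell(B)$.
\end{cor}

\begin{proof}
Apply \S\ref{SS:crys} with $A=0$. The kernel of $\bP\to M_p(B)_{\C_p}$ is unipotent by Proposition~\ref{P:companion}(b), and the image is reductive. So the kernel is the unipotent radical of $\bP$. Now use Proposition~\ref{P:companion}(a) and Theorem~\ref{T:B}.
\end{proof}

\begin{exa}
Let $B$ be ordinary of dimension $g$, with multiplication by a totally real field $F$ of degree $g$. Suppose that $M_\ell(B)$ is a form of $\SL_2^g$. The module $V_pB$ is free of rank one over $F\otimes\Q_p$, and Corollary~\ref{C:Levi} shows that $\Gamma_p(B)$ is open in $(\mathcal O_F\otimes\Z_p)^\times$. For the universal Hilbert--Blumenthal family, this goes back to Ribet \cite{Rib75}. Here the base is arbitrary, and may for instance be a curve.
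\end{exa}

\begin{thm}\label{T:ordinary}
Let $A$ be absolutely simple of positive $p$-rank, and let $B\ne0$ be ordinary. Then $A$ is potentially torsion infinite for $B$ if and only if $I_AI_B/I_B$ is finite.
\end{thm}

\begin{proof}
The Galois group of $I_AI_B/I_B$ is the kernel of $\Gamma_p(A\times B)\to\Gamma_p(B)$. By Theorem~\ref{T:B}, it is finite if and only if $N_p=1$.

If $N_p=1$, then $(V_pA)^{N_p}=V_pA\ne0$. Lemmas~\ref{L:p to l} and~\ref{L:Frob} give $N_\ell=1$ for $\ell\neq p$.

Conversely, suppose that $N_\ell=1$. By Proposition~\ref{P:companion}(a), $\bM$ acts on $\bV_B$ with finite kernel. By Proposition~\ref{P:companion}(b), the identity component of the kernel of $\bP$ on $\bS_B$ is then unipotent. Its image in $M_p(A\times B)_{\C_p}$ is $N_p$, which is reductive. Hence $N_p=1$. We conclude by Theorem~\ref{T:criterion}.
\end{proof}

\subsection{Intersections of Igusa towers}

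\begin{cor}\label{C:disjoint}
Let $A$ and $B\ne0$ be abelian varieties over $K$ such that $M_\ell(A\times B)=M_\ell(A)\times M_\ell(B)$ for some $\ell\ne p$. Then $I_A\cap K_B^{\perf}$ is finite over $K\Fb$.
\end{cor}

\begin{proof}
By Proposition~\ref{P:companion}(a), $\bM$ is the product of its images on $\bV_A$ and $\bV_B$. A parabolic subgroup of a product is a product, so $M_p(A\times B)=M_p(A)\times M_p(B)$. Thus $N_p=M_p(A)$. By \eqref{E:contains}, the image of $H_B$ is open in $\Gamma_p(A)$.
\end{proof}

\begin{cor}\label{C:elliptic}
Let $E$ and $E'$ be non-isotrivial elliptic curves over $K$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $E$ and $E'$ are isogenous over $\Kb$;
\item $E$ is potentially torsion infinite for $E'$;
\item $I_E\cap I_{E'}$ is infinite over $K\Fb$.
\end{enumerate}
\end{cor}

\begin{proof}
Fix $\ell\neq p$. Both curves are ordinary, with geometric endomorphism ring $\Z$. By \ref{F:Tate} and \ref{F:ss}, both have $M_\ell=\SL_2$. Their Igusa towers are infinite by Corollary~\ref{C:Levi}. If (a) holds, then (b) is clear. Moreover, the two characters $\Pi_K\to\Z_p^\times$ then have the same $n$-th power for some $n\geq1$, which gives (c).

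Suppose that (b) or (c) holds. By Theorem~\ref{T:criterion} or Corollary~\ref{C:disjoint}, the group $M=M_\ell(E\times E')$ is a proper subgroup of $\SL_2\times\SL_2$. Its Lie algebra is therefore $\mathfrak{sl}_2$, and $\Hom_M(V_\ell E,V_\ell E')$ is a line spanned by an isomorphism. The connected group $G_\ell(E\times E')$ acts on this line by a character. The square of that character is trivial, because $V_\ell E$ and $V_\ell E'$ have the same determinant. The character is thus trivial, and \ref{F:Tate} provides an isogeny over a finite extension of $K$.
\end{proof}

\end{document}
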